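\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylem}[thm]{Key Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{Stability of Fibrations over Non-Uniruled Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic fibration of a projective manifold over a variety of general type
is shown to survive all small deformations of the manifold. The general fibre
always deforms, and the map itself deforms if the base has rational
singularities. Neither flatness nor any condition on the fibres is assumed.
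Over a smooth non-uniruled base, the deformations which preserve the fibration
are characterized by the Hodge decomposition of $H^1$ with unitary
coefficients.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a theorem of Siu \cite{Siu87} and Beauville (appendix to \cite{Cat91}), the
fundamental group of a compact K\"ahler manifold decides whether it maps onto a
curve of genus at least two. Such a map therefore persists when the manifold is
deformed. Catanese \cite{Cat91} extended this to bases of Albanese general type,
again by topological means. An arbitrary variety of general type may be simply
connected, and then one has to turn to deformation theory. The results of
Kodaira \cite{Kod63} and Horikawa \cite{Hor76} apply if the fibres carry no
holomorphic $1$-forms. Ran \cite{Ran91} gave further stability theorems for
fibre spaces, and Patakfalvi \cite{Pat16} treated families of stable varieties
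over a stable base. In the last result the map is flat, and both the base and
the fibres are canonically polarized with mild singularities.

This note answers the stability question for all holomorphic fibrations of
projective manifolds over varieties of general type, and over non-uniruled
manifolds. A \emph{fibration} is a dominant rational map $f:X\dashrightarrow B$
with connected general fibres, from a projective manifold to a normal projective
variety with $0<\dim B<\dim X$. It is \emph{proper in codimension one} if it
restricts to a proper morphism $X_U\to U$ of Zariski open sets such that
$B\setminus U$ has codimension at least two. Every holomorphic fibration has
this property. Two notions of stability have to be distinguished:

\begin{Def}
A deformation of $X$ is a proper smooth morphism $\XX\to S$ to a germ $(S,0)$ of
complex space, with central fibre $X_0=X$.
\begin{itemize}
\item[(i)] A holomorphic fibration $f:X\to B$ extends to $\XX$ if it is the
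central fibre of an $S$-morphism $\XX\to\mathcal{B}$, with $\mathcal{B}$ proper
and flat over $S$. It is stable if it extends to every deformation.
\item[(ii)] A fibration which is proper in codimension one is generically stable
if, for every deformation, the relative Douady space of $\XX/S$ is smooth over
$S$ at the point given by a general fibre of $f$.
\end{itemize}
\end{Def}

The main result is

\begin{thm}[Stability Theorem]\label{main-thm}
Let $f:X\dashrightarrow B$ be a fibration over a variety of general type.
\begin{itemize}
\item[(i)] If $f$ is holomorphic, or more generally proper in codimension one,
then $f$ is generically stable.
\item[(ii)] If $f$ is holomorphic and $B$ has rational singularities, then $f$
is stable.
\end{itemize}
\end{thm}

Here $B$ is of general type if a resolution of $B$ is. In (i) its singularities
are arbitrary normal ones. In (ii) the condition on them cannot be dropped, see
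subsection~\ref{ex-ssec}. For algebraic families one obtains

\begin{cor}\label{fam-cor}
Let $\XX\to S$ be a smooth projective family over a smooth connected algebraic
curve. If one fibre has a holomorphic fibration over a $p$-dimensional variety
of general type, then the general fibre has a dominant rational map to a
$p$-dimensional variety of general type.
\end{cor}

If the base is only assumed not to be uniruled, a fibration can be destroyed: a
product of elliptic curves deforms to a simple abelian surface. The second
theorem says that this always has a Hodge theoretic reason. A unitary local
system $\VV$ on $B$ pulls back to $X$ and extends to $\XX$, and the spaces
$H^1(X_s,\VV)$ are all identified with $H^1(X,\VV)$. Call a subspace
$W\subset H^1(X,\VV)$ a \emph{Hodge substructure at $s$} if
\[ W=\bigl(W\cap H^{1,0}(X_s,\VV)\bigr)\oplus\bigl(W\cap H^{0,1}(X_s,\VV)\bigr). \]

\begin{thm}\label{hodge-thm}
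Let $f:X\to B$ be a holomorphic fibration over a projective manifold which is
not uniruled.
\begin{itemize}
\item[(i)] If $T_B$ has no non-zero unitary flat direct summand, then $f$ is
stable. This applies if $\pi_1(B)$ is finite, or if the topological Euler number
of $B$ is not zero.
\item[(ii)] Let $\XX\to S$ be a deformation over a smooth germ. Then $f$ extends
to $\XX$ if and only if, for every unitary local system $\VV$ on $B$, the
subspace $f^*H^1(B,\VV)$ is a Hodge substructure at all $s$ near $0$.
\end{itemize}
\end{thm}

One natural question is not settled here: I do not know whether
Theorem~\ref{main-thm}(i) has an analogue for every rational fibration. It does
cover all of them if $B$ contains no uniruled divisor, see
subsection~\ref{ex-ssec}.

The proofs proceed in four steps.
\begin{itemize}
\item[(a)] The obstruction to extending $f$ to the next infinitesimal order is a
homomorphism $\kappa:\Omega^1_B\to R^1f_*\OO_X$.

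\item[(b)] Quotients of $\Omega^1_B$ have non-negative degree, while subsheaves
of $R^1f_*\OO_X$ have non-positive degree. This leaves only a borderline case:
\begin{prop}\label{flat-prop}
Let $f:X\dashrightarrow B$ be a fibration over a variety which is not uniruled.
Assume that $f$ is proper over a Zariski open set $U\subset B_\reg$ whose
complement in $B$ has codimension at least two. Let
$\kappa:\Omega^1_U\to R^1f_*\OO_{X_U}$ be a non-zero homomorphism. Then there
are a unitary flat bundle $Q$ on $B_\reg$ and a homomorphism
$\bar\kappa:\Omega^1_{B_\reg}\to Q$ which is surjective in codimension one and
has the same kernel as $\kappa$ on a dense open set.
\end{prop}

\item[(c)] Dually, $Q$ is a space of multivalued vector fields on $B_\reg$. Their
monodromy around the singularities of $B$ may be infinite. Nevertheless they can
be integrated for all time:
\begin{keylem}\label{key-lem}
Let $B$ be a normal projective variety of dimension $p$. Assume that there is a
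non-zero homomorphism from $\Omega^1_{B_\reg}$ to a unitary flat bundle on
$B_\reg$. Then there is a holomorphic map $\CC\times P\to B$ of generic rank
$p$, where $P$ is a polydisc of dimension $p-1$. In particular $B$ is not of
general type.
\end{keylem}

\item[(d)] If $B$ is smooth, $Q^\vee$ is a direct summand of $T_B$. The
projection onto it is a twisted $1$-form. The Hodge condition lets this form
deform, and its local primitives show that $\kappa$ vanishes.
\end{itemize}

Step (a) is standard, see \cite{Hor76,Wah76,Ran91,BHPS13}. The idea of comparing
the cotangent sheaf of the base with a Hodge bundle is taken from earlier work,
in particular \cite{Pat16}. Generic semipositivity was used for the related
problem of deforming a map between fixed varieties by Hwang, Kebekus and
Peternell \cite{HKP06}. The splitting in (d) is a theorem of Loray, Pereira and
Touzet \cite{LPT18}. What is added here is the treatment of the borderline case,
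which removes the need for strict positivity on either side.

\subsubsection*{Notation}

The ground field is $\CC$, and sheaves are taken in the analytic topology. We
put $p=\dim B$ and $d=\dim X-p$. The smooth locus of $B$ is $B_\reg$, and
$\Delta_R\subset\CC$ is the disc of radius $R$ around $0$. A unitary flat bundle
is the holomorphic bundle of a local system with unitary monodromy, together
with its flat metric. Artin rings are local $\CC$-algebras of finite dimension.

\section{The obstruction}

This section constructs $\kappa$, explains why its vanishing implies stability,
and proves Proposition~\ref{flat-prop}. It ends with examples.

\subsection{Lifting functions}

Let $f:Y\to U$ be a proper holomorphic map with $f_*\OO_Y=\OO_U$, and let $Y_A$
be a flat deformation of $Y$ over an Artin ring $A$. We say that \emph{functions
lift to $Y_A$} if $f_*\OO_{Y_A}\to\OO_U$ is a surjective map of sheaves.

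\begin{lem}\label{obs-lem}
\begin{itemize}
\item[(i)] If functions lift to $Y_A$, then $U_A=(U,f_*\OO_{Y_A})$ is a flat
deformation of $U$, and $f$ extends to a morphism $f_A:Y_A\to U_A$.
\item[(ii)] Let $A'=A/(t)$, where $t\neq0$ and $t\,\mathfrak{m}_A=0$. Assume that
functions lift to $Y_{A'}$. Then there is a homomorphism
$\kappa:\Omega^1_U\to R^1f_*\OO_Y$ such that a germ $g\in\OO_U$ lifts to
$f_*\OO_{Y_A}$ if and only if $\kappa(dg)=0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) For a finite $A$-module $M$ put $T(M)=f_*(\OO_{Y_A}\otimes_AM)$. This functor
is left exact. The natural map $T(A)\otimes_AM\to T(M)$ is surjective for $M=\CC$
by assumption, and hence for all $M$ by induction on the length. It follows that
$T$ is exact. A presentation of $M$ now shows that the natural map is bijective.
So $T(A)$ is flat over $A$, with reduction $\OO_U$. Lifting the coordinates of a
local embedding of $U$ and applying Grauert's coherence theorem, one sees that
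$U_A$ is a complex space.

(ii) The sequence $0\to\OO_Y\to\OO_{Y_A}\to\OO_{Y_{A'}}\to0$ has a connecting map
\[ \delta:f_*\OO_{Y_{A'}}\to R^1f_*\OO_Y. \]
It sends a function to the cocycle of differences of its local lifts, so it is an
$A$-linear derivation. Its target is killed by $\mathfrak{m}_A$. By (i) it
therefore descends to a derivation of $\OO_U$, which defines $\kappa$.
\end{proof}

\begin{lem}\label{conv-lem}
Let $f:X\dashrightarrow B$ be a fibration which is proper over a dense Zariski
open set $U$, and let $\XX\to S$ be a deformation of $X$.
\begin{itemize}
\item[(i)] Assume that functions on $U$ lift to every deformation of $X_U$ over
an Artin ring. Let $F$ be a fibre over a point of $U_\reg$ along which $f$ is
smooth. Then the relative Douady space is smooth over $S$ at $[F]$, and its
universal family maps to $\XX$ by a local isomorphism along $F$.
\item[(ii)] Assume that $U=B$ and that functions lift to $X_k=\XX\times_SS_k$ for
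all infinitesimal neighbourhoods $S_k$ of $0\in S$. Then $f$ extends to $\XX$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $A$ be an Artin ring over $S$. The morphism $f_A$ is smooth along $F$. If
$F_A\subset X_A$ is a flat deformation of $F$, then $H^0(F_A,\OO)=A$, so $f_A$
maps $F_A$ to an $A$-valued point of $U_A$. The fibre of $f_A$ over this point
contains $F_A$. Both are flat with reduction $F$, so they are equal. Thus the
deformations of $F$ in $X_A$ correspond to the $A$-valued points of $U_A$ through
$f(F)$. Since $U_A$ is smooth over $A$ at $f(F)$, such points lift along
surjections of Artin rings, and this proves smoothness. Over $0\in S$ the Douady
space is identified with $U$ near $[F]$, and the universal family with $X_U$. The
last assertion follows.

(ii) Lemma~\ref{obs-lem} gives compatible flat deformations $B_k$ of $B$ and
morphisms $X_k\to B_k$. Let $\mathcal{B}'\to T$ be a versal deformation of $B$
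\cite{Gra74}. The morphisms from fibres of $\XX$ to fibres of $\mathcal{B}'$ are
parametrized by a complex space $\mathcal{M}$ over $S\times T$ \cite{Pou69}. By
versality, the maps $X_k\to B_k$ define a formal section of $\mathcal{M}\to S$
through $[f]$. By Artin's approximation theorem \cite{Art68} there is a
holomorphic section through $[f]$, and this is an extension of $f$.
\end{proof}

The next lemma allows us to test the vanishing of $\kappa$ at a general point.

\begin{lem}\label{tf-lem}
Let $f:X\dashrightarrow B$ be a fibration which is proper over a Zariski open set
$U$ with rational singularities. Then $R^1f_*\OO_{X_U}$ is torsion free.
\end{lem}

\begin{proof}
Choose smooth projective modifications $X'\to X$ and $\pi:B'\to B$ such that $f$
induces a morphism $f':X'\to B'$ which is smooth outside a normal crossing
divisor of $B'$. For such a morphism $R^1f'_*\OO_{X'}$ is locally free, by a
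theorem of Koll\'ar \cite[Thm.~2.6]{Kol86}. Since $X$ is smooth,
$R^1f_*\OO_{X_U}=R^1(\pi f')_*\OO_{X'}$ on $U$. In the Leray sequence
\[ 0\to R^1\pi_*\OO_{B'}\to R^1(\pi f')_*\OO_{X'}\to\pi_*R^1f'_*\OO_{X'} \]
the first term vanishes on $U$ and the last term is torsion free.
\end{proof}

\subsection{Proof of Proposition~\ref{flat-prop}}

We use the following form of Miyaoka's generic semipositivity theorem.

\begin{thm}[\cite{BDPP13,CP19}]\label{cp-thm}
On a projective manifold which is not uniruled, the determinant of every torsion
free quotient of the cotangent bundle is pseudo-effective. In particular this
holds for the canonical bundle.
\end{thm}

We may remove from $U$ closed subvarieties of codimension at least two. By
Lemma~\ref{tf-lem} we can thus assume that $\mathcal{R}=R^1f_*\OO_{X_U}$ is locally
free. Then $\kappa$ is a section over $U$ of a reflexive algebraic sheaf on the
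normal variety $B$. It extends to $B$ and is therefore algebraic. Let
$Q\subset\mathcal{R}$ be its image, of rank $r\geq1$. Shrinking $U$ again, we
arrange that $Q$ is locally free, and that there is a smooth divisor $D\subset U$
outside which $f$ is smooth and $Q$ is a subbundle of $\mathcal{R}$.

A general complete intersection curve $C$ of sufficiently ample divisors on $B$ is
smooth, lies in $U$ and meets every component of $D$. (For $p=1$ take $C=B$.) On a
resolution of $B$ which is an isomorphism over $U$, these curves form a covering
family and $Q$ extends to a torsion free quotient of the cotangent bundle. Hence
\begin{equation}\label{deg-eq}
\deg Q_{|C}\geq0.
\end{equation}

\noindent\textbf{Step 1.} \emph{The Hodge metric.}
Fix a K\"ahler form $\omega$ on $X$. For $b\in U\setminus D$ let $F_b=f^{-1}(b)$,
and give $\mathcal{R}_b=H^{0,1}(F_b)$ the $L^2$ norm of harmonic forms. This is
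the Hodge metric of a polarized variation of Hodge structure of weight one, so it
is Griffiths semi-negative on $\mathcal{R}$ \cite{Gri70}. The induced metric on
the subbundle $Q$ is semi-negative as well.

Holomorphic sections of $\mathcal{R}$ have locally bounded norm, also near $D$.
Indeed, a section $a$ over a Stein open set $V\subset U$ is represented by a
smooth $\bar\partial$-closed $(0,1)$-form $\alpha$ on $f^{-1}(V)$. Harmonic forms
minimize the norm in their class, so
\[ \|a(b)\|^2\leq\frac{1}{d!}\int_{F_b}|\alpha|^2\,\omega^d
   \qquad(b\in V\setminus D). \]
The right hand side is locally bounded on $V$, because $f$ is proper and the
smooth fibres have constant volume.

\smallskip
\noindent\textbf{Step 2.} \emph{$Q$ is flat outside $D$.}
For a local frame $a_1,\dots,a_r$ of $Q$ put
\[ \psi=\log\|a_1\wedge\dots\wedge a_r\|^2. \]
By Step 1 this function is plurisubharmonic outside $D$ and locally bounded above.
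So $\psi_{|C}$ extends to a subharmonic function across $C\cap D$. The positive
measures $\frac{i}{2\pi}\partial\bar\partial\psi_{|C}$ patch to a measure on $C$
of total mass $-\deg Q_{|C}$. By (\ref{deg-eq}) this measure is zero, that is,
\begin{equation}\label{harm-eq}
\psi_{|C}\ \text{is harmonic, also at the points of }C\cap D.
\end{equation}
The tangent vectors of the curves $C$ are dense in the tangent bundle of
$U\setminus D$, so $\partial\bar\partial\psi=0$ there. Thus the curvature of $Q$
is semi-negative with trace zero, and it vanishes.

\smallskip
\noindent\textbf{Step 3.} \emph{The flat structure extends.}
Let $V\subset U$ be a polydisc with $D\cap V=\{z_1=0\}$. The monodromy of $Q$
around $D$ is unitary and can be diagonalized. Hence $Q$ has an orthogonal
holomorphic frame $e_1,\dots,e_r$ on $V\setminus D$ such that
\[ \|e_j\|=|z_1|^{\beta_j},\qquad 0\leq\beta_j<1, \]
and such that the multivalued sections $z_1^{-\beta_j}e_j$ are flat. Write
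$a_i=\sum_jc_{ij}e_j$ for a frame $(a_i)$ of $Q$ on $V$. The $a_i$ are bounded and
$\beta_j<1$, so the $c_{ij}$ are holomorphic on $V$. Now
\[ \psi=\log|\det(c_{ij})|^2+\Bigl(\sum_j\beta_j\Bigr)\log|z_1|^2. \]
Apply (\ref{harm-eq}) to a general curve $C$ which meets $D\cap V$. It shows that
all $\beta_j$ are zero and that $\det(c_{ij})$ does not vanish identically on $D$.
As the determinant has no zeros outside $D$, it has none at all. So $(e_j)$ is a
flat orthonormal frame of $Q$ on the whole of $V$.

Therefore $Q$ is unitary flat on $U$. Since $B_\reg\setminus U$ has codimension at
least two in a manifold, the local system extends to $B_\reg$, and the surjection
$\Omega^1_U\to Q$ extends to a homomorphism $\bar\kappa$ by Hartogs' theorem.
\qed

\subsection{Counterexamples, and rational fibrations}\label{ex-ssec}

First, Theorem~\ref{hodge-thm} fails for uniruled bases. Blow up the nine base
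points of a general pencil of plane cubics. The resulting surface is fibred over
$\PP^1$ by $|-K|$, and the Hodge condition is empty. After a general displacement
of the nine points $|-K|$ consists of a single curve.

Second, Theorem~\ref{main-thm}(ii) needs its hypothesis on the singularities. Let
$Y\subset\PP^3$ be a smooth quintic containing a smooth plane cubic $E$, so that
$E^2=-3$. The bundle $K_Y+E$ is trivial on $E$, and it is base point free because
$K_Y$ is very ample and $H^1(Y,K_Y)=0$. It defines the contraction $Y\to B$ of
$E$. The normal surface $B$ is of general type, and $\chi(\OO_B)>\chi(\OO_Y)$. Let
$f:Y\times\PP^1\to B$ be the induced fibration, and deform $Y$ to quintics $Y_s$
of Picard number one. An extension of $f$ would contract the factor $\PP^1$ and
give birational morphisms $Y_s\to B_s$ to normal surfaces. No curve on $Y_s$ can
be contracted, so $B_s\cong Y_s$. This contradicts the constancy of
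$\chi(\OO_{B_s})$.

Finally, let $f:X\dashrightarrow B$ be any fibration over a variety of general
type. Resolve it by a sequence $\mu:X'\to X$ of blow-ups with smooth centres over
the indeterminacy locus $I$, and put $Z=f\mu(\mu^{-1}(I))$. For $x\in I$ the set
$f\mu(\mu^{-1}(x))$ is rationally chain connected and is not a point. So $Z$ is a
union of rational curves, and $f$ is proper over $B\setminus Z$. If $B$ contains
no uniruled prime divisor, it follows that $f$ is proper in codimension one.

\section{The Stability Theorem}

\subsection{The Key Lemma}

Let $\bar\kappa:\Omega^1_{B_\reg}\to Q$ be the given homomorphism and
$\bar\kappa^\vee:Q^\vee\to T_{B_\reg}$ its dual. A local flat orthonormal frame of
$Q^\vee$ is mapped to holomorphic vector fields $v_1,\dots,v_r$. For a holomorphic
function $g$ on an open set $\Omega\subset B$ and $k\geq1$ put
\[ N_k(g)=\sum_{i_1,\dots,i_k=1}^r|v_{i_1}\cdots v_{i_k}g|^2. \]
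Two such frames differ by a constant unitary matrix. So $N_k(g)$ is a well
defined, continuous plurisubharmonic function on $\Omega\cap B_\reg$.

\smallskip
\noindent\textbf{Step 1.} \emph{Every point $b\in\Omega$ has a neighbourhood
$\Omega'$ and a constant $M$ such that}
\begin{equation}\label{cauchy-eq}
N_k(g)\leq(k!\,M^k)^2\quad\text{on }\Omega'\cap B_\reg,\text{ for all }k\geq1.
\end{equation}

Near a smooth point this follows from Cauchy's inequality. One shrinks a polydisc
$k$ times, each time by a distance $\rho/k$, and each vector field multiplies the
supremum by at most a constant times $k/\rho$. Since $k^k\leq e^kk!$, an estimate
of the form (\ref{cauchy-eq}) holds on every compact subset of
$\Omega\cap B_\reg$.

Now let $b$ be singular. After shrinking $\Omega$ there is a finite surjective map
$\pi$ from $\Omega$ to a neighbourhood of $0=\pi(b)$ in $\CC^p$. As $B$ is normal,
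the image $\Sigma$ of the singular locus has codimension at least two. Choose
linear coordinates $(z_1,z')$ such that $0$ is an isolated point of
$\Sigma\cap\{z'=0\}$. For suitable small $\rho,\eta>0$ the compact set
\[ K=\pi^{-1}\{|z_1|=\rho,\ |z'|\leq\eta\} \]
lies in $B_\reg$. Put $\Omega'=\pi^{-1}\{|z_1|<\rho,\ |z'|<\eta\}$. For $z'$
outside an analytic set of dimension at most $p-2$, the curve
$\pi^{-1}(\Delta_\rho\times\{z'\})$ lies in $B_\reg$ and has its boundary in $K$.
On this curve $N_k(g)\leq\max_KN_k(g)$ by the maximum principle. The union of these
curves is dense in $\Omega'$, which proves (\ref{cauchy-eq}).

\smallskip
\noindent\textbf{Step 2.} \emph{Derivatives along a flow.}
Choose a local flat section $e$ of $Q^\vee$ of length one such that
$\bar\kappa^\vee(e)$ has no zeros. A flow box for this vector field is an open
embedding $\Psi:\Delta_{R_0}\times P\to B_\reg$ with
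\begin{equation}\label{flow-eq}
\frac{\partial\Psi}{\partial t}=\bar\kappa^\vee(e)\circ\Psi,
\end{equation}
where $t$ is the coordinate on the first factor.

Suppose that $\Psi$ has been extended to a holomorphic map
$\Delta_R\times P\to B$. It is allowed to meet the singular locus. The set
$W=\Psi^{-1}(B_\reg)$ is the complement of a proper analytic subset, hence
connected and dense. On its universal covering, $e$ continues to a flat section of
$\Psi^*Q^\vee$ of length one, and (\ref{flow-eq}) remains true by the identity
theorem. Locally this section is the first member of a flat orthonormal frame.
Consequently
\[ \Bigl|\frac{\partial^k(g\circ\Psi)}{\partial t^k}\Bigr|^2\leq N_k(g)\circ\Psi
   \quad\text{on }W\cap\Psi^{-1}(\Omega). \]
By Step 1 and the density of $W$,
\begin{equation}\label{der-eq}
\Bigl|\frac{\partial^k(g\circ\Psi)}{\partial t^k}\Bigr|\leq k!\,M^k
\quad\text{on all of }\Psi^{-1}(\Omega'),\text{ for }k\geq1.
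\end{equation}

\noindent\textbf{Step 3.} \emph{The flow extends to $\CC\times P$.}
Cover $B$ by finitely many open sets $\Omega'_j\Subset\Omega_j$ with two
properties: $\Omega_j$ is a closed analytic subset of an open set
$G_j\subset\CC^{n_j}$, and (\ref{cauchy-eq}) holds on $\Omega'_j$ for all
coordinate functions, with a common constant $M$. Let
$(t_0,w_0)\in\Delta_R\times P$ be mapped to $\Omega'_j$, and expand the coordinates
of $\Psi(t,w)$ in powers of $t-t_0$. By (\ref{der-eq}) there is a $\delta>0$,
depending only on $M$ and on the cover, such that these series converge for
$|t-t_0|<\delta$, uniformly for $w$ near $w_0$, with values in $G_j$. By the
identity theorem the values lie in $\Omega_j$.

For fixed $w$ these local extensions agree with $\Psi$ and with each other. Indeed,
if two discs of radius $\delta$ with centres in $\Delta_R$ meet, their
intersection is connected and meets $\Delta_R$. So $\Psi$ extends to
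$\Delta_{R+\delta}\times P$. Since $\delta$ does not depend on $R$, it extends to
$\CC\times P$.

\smallskip
It remains to prove the last assertion. By a theorem of Kobayashi and Ochiai
\cite[Thm.~2]{KO75}, a meromorphic map of rank $p$ to a compact $p$-dimensional
space of general type, defined outside a proper analytic subset of a connected
manifold, extends meromorphically across this subset. If $B$ were of general type,
$\Psi$ would thus extend meromorphically to $\PP^1\times P$. Rational curves would
then cover a set of positive measure in $B$, and $B$ would be uniruled. This is
impossible for a variety of general type.
\qed

\subsection{Proof of the Stability Theorem}

Let $U\subset B$ be a Zariski open set with rational singularities over which $f$
is proper, and whose complement has codimension at least two. In case (i) we can
take $U\subset B_\reg$, and in case (ii) we take $U=B$.

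\smallskip
\noindent\textit{Claim.} Every homomorphism
$\kappa:\Omega^1_U\to R^1f_*\OO_{X_U}$ is zero.

\begin{proof}
Otherwise $\kappa$ is non-zero on $U_\reg$, by Lemma~\ref{tf-lem}. A variety of
general type is not uniruled, so Proposition~\ref{flat-prop} provides a non-zero
homomorphism from $\Omega^1_{B_\reg}$ to a unitary flat bundle. This contradicts
the Key Lemma.
\end{proof}

By Lemma~\ref{obs-lem} and induction on the length, functions lift to every
deformation of $X_U$ over an Artin ring. Both parts of Theorem~\ref{main-thm} now
follow from Lemma~\ref{conv-lem}.
\qed

\subsection{Proof of Corollary~\ref{fam-cor}}

Let $f:X_0\to B$ be the given fibration. By Theorem~\ref{main-thm}(i) the relative
Hilbert scheme is smooth over $S$ at the general fibres of $f$. Let $\mathcal{H}$
be the normalization of the component containing them. In the Stein factorization
$\mathcal{H}\to S'\to S$, the second map is \'etale at the image of these points.
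Replacing $S$ by $S'$, we may assume that $\mathcal{H}\to S$ has connected fibres.
Let $e:\mathcal{U}\to\XX$ be the evaluation map of the universal family. It is
proper, and $\mathcal{U}$ is irreducible.

\smallskip
\noindent\textit{Claim.} The map $e$ is birational.

\begin{proof}
Let $x\in X_0$ be general, and let $F$ be the fibre of $f$ through $x$. Let
$Z\ni x$ be a subscheme parametrized by $\mathcal{H}_0$. Its support has pure
dimension $d$. Since $\mathcal{H}_0$ is connected, its cycle is numerically
equivalent to $F$. For ample divisors $A$ on $B$ and $H$ on $X_0$ we get
$Z\cdot f^*A\cdot H^{d-1}=0$, so $f$ maps every irreducible component of $Z$ to a
point. Hence $F\subset Z$, and $Z=F$ because the Hilbert polynomials agree. Thus
$e^{-1}(x)$ is a single point, at which $e$ is a local isomorphism by
Lemma~\ref{conv-lem}. The claim follows.
\end{proof}

For general $s$ we obtain a dominant rational map
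$X_s\dashrightarrow\mathcal{H}_s$ to an irreducible variety of dimension $p$. One
component of $\mathcal{H}_0$ is birational to $B$. In a proper algebraic family
over a curve with irreducible total space and connected fibres, the plurigenera of
a very general fibre are at least those of any component of a special fibre
\cite{Tak07}. So the geometric generic fibre of $\mathcal{H}\to S$ is of general
type, and hence so is $\mathcal{H}_s$ for general $s$.
\qed

\subsection{Proof of Theorem~\ref{hodge-thm}}

Now $B$ is smooth and not uniruled, so $K_B$ is pseudo-effective. The Key Lemma is
replaced by

\begin{thm}[{\cite[\S5]{LPT18}}]\label{lpt-thm}
Let $B$ be a compact K\"ahler manifold with $K_B$ pseudo-effective. Then every
saturated subsheaf $\mathcal{G}\subset T_B$ with $c_1(\mathcal{G})=0$ in
$H^2(B,\mathbb{R})$ is a subbundle and a holomorphic direct summand of $T_B$.
\end{thm}

Let $\kappa:\Omega^1_B\to R^1f_*\OO_X$ be non-zero, and let
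$\bar\kappa:\Omega^1_B\to Q$ be given by Proposition~\ref{flat-prop}. The locally
free subsheaf $Q^\vee\subset T_B$ is a subbundle in codimension one, hence
saturated. By Theorem~\ref{lpt-thm} there is a holomorphic projection
\begin{equation}\label{tau-eq}
\tau:T_B\to Q^\vee,\qquad\tau\circ\bar\kappa^\vee=\mathrm{id}.
\end{equation}

Under the hypothesis of (i) this is impossible. So all obstructions vanish, and $f$
is stable by Lemmas~\ref{obs-lem} and~\ref{conv-lem}. A non-zero unitary flat
summand of $T_B$ forces $c_p(B)=0$. If $\pi_1(B)$ is finite, it also gives a
non-zero holomorphic $1$-form on the simply connected projective manifold covering
$B$, which cannot exist. This completes the proof of (i).

In (ii), assume first that $f$ extends. Then the nearby $B_s$ are compact K\"ahler
manifolds, and $f^*H^1(B,\VV)$ is the image of $H^1(B_s,\VV)$ under a holomorphic
map. So it is a Hodge substructure at $s$.

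Conversely, assume the Hodge condition. By Lemma~\ref{conv-lem} it is enough to
show that functions lift over every Artin quotient of $\OO_{S,0}$. If this fails,
take a quotient $A$ of minimal length for which it fails. Lemma~\ref{obs-lem} gives
an obstruction $\kappa\neq0$. Let $\tau$ be as in (\ref{tau-eq}), let $\VV$ be the
local system of $Q^\vee$, and put $W=f^*H^1(B,\VV)$. We regard $\tau$ as a
holomorphic $1$-form with values in $\VV$. On a compact K\"ahler manifold such
forms are closed.

\smallskip
\noindent\textit{Claim.} There is a holomorphic relative $1$-form $(\tau_s)$ on
$\XX/S$ with values in $\VV$, such that $\tau_0=f^*\tau$ and $[\tau_s]\in W$ for
all $s$ near $0$.

\begin{proof}
The dimensions of $H^{1,0}(X_s,\VV)$ and $H^{0,1}(X_s,\VV)$ are upper
semicontinuous and have constant sum, so they are constant. By Grauert's theorem
the spaces $H^0(X_s,\Omega^1\otimes\VV)$ form a holomorphic vector bundle on $S$.
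Taking periods embeds it holomorphically in the trivial bundle with fibre
$H^1(X,\VV)$. The dimensions of $W\cap H^{1,0}(X_s,\VV)$ and
$W\cap H^{0,1}(X_s,\VV)$ are again upper semicontinuous, and their sum is $\dim W$
by assumption. So the spaces $W\cap H^{1,0}(X_s,\VV)$ form a holomorphic
subbundle. Take a section of it through $f^*\tau$.
\end{proof}

Let $V\subset B$ be a small ball on which $\kappa$ and $\bar\kappa$ have the same
kernel. In a flat frame of $\VV$ write $\tau=(dg_1,\dots,dg_r)$ on $V$. A
differentiable trivialization of $\XX\to S$ identifies $f^{-1}(V)\times S$ with an
open set $\mathcal{N}\subset\XX$. Its fibres over $S$ are connected, and $\tau_s$
is exact on them because $[\tau_s]\in W$ and $H^1(V,\VV)=0$. Integrate $\tau_s$
along these fibres, starting from a holomorphic section of $\mathcal{N}\to S$. Up
to additive constants this gives holomorphic functions on $\mathcal{N}$ which
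extend $g_1\circ f,\dots,g_r\circ f$.

Thus the $g_i$ lift over $A$, and $\kappa(dg_i)=0$ for all $i$. Then also
$\bar\kappa(dg_i)=0$, which means that $\tau\circ\bar\kappa^\vee=0$ on $V$. This
contradicts (\ref{tau-eq}).
\qed

\end{document}
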